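# The largest reciprocal sum of a set with no subsum equal to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda(N)$ be the largest value of $\sum_{n\in A}1/n$ over sets $A\subseteq\{1,\dots,N\}$ having no subset whose reciprocals sum to $1$. We prove that $\lambda(N)\sim\frac{e^\gamma}{2}(\log\log N)^2$. The best previous upper bound was $(\log N)^{4/5+o(1)}$. The same method shows that the asymptotically optimal base in Croot's colouring theorem is $e^2$.

## 1. Introduction

The *mass* of a set $A$ of positive integers is $R(A)=\sum_{n\in A}1/n$. A *subsum* of $A$ is a number $R(S)$ with $S\subseteq A$. We call $A$ *1-free* if $1$ is not a subsum, and we put
$$\lambda(N)=\max\{R(A): A\subseteq\{1,\dots,N\}\text{ is 1-free}\}.$$

### Previous results

Croot [4] proved a conjecture of Erdős and Graham [5]: for large $r$, the integers in $[2,e^{167000r}]$ cannot be partitioned into $r$ 1-free sets. His argument applies only to smooth numbers and does not give $\lambda(N)=o(\log N)$.

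Bloom [2] proved that $\lambda(N)\ll\log N\,\log\log\log N/\log\log N$. The best bounds known until now were
$$(\log\log N)^2\ll\lambda(N)\le(\log N)^{4/5+o(1)}.$$
The upper bound is due to Liu and Sawhney [7]. The lower bound is due to Pomerance (see [2, Appendix A]), whose construction has mass $(\frac12+o(1))(\log\log N)^2$.

Bloom suggested that $\lambda(N)\le(\log N)^{o(1)}$, and Liu and Sawhney posed this as an open problem. Erdős speculated that a large multiple of $(\log\log N)^2$ might already force a subsum equal to $1$ (see [3]).

### New results

We confirm Erdős's speculation and find the asymptotic formula. Here $\gamma$ is Euler's constant.

**Theorem 1.** *For large $N$,*
$$\lambda(N)=\frac{e^\gamma}{2}(\log\log N)^2+O(\log\log N\cdot\log\log\log N).$$

The upper bound comes from a structure theorem. Let
$$\mathcal P=\{pm:\ p\text{ is prime and every prime factor of }m\text{ is at most }\log p\}.$$

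**Theorem 2.** *If $N$ is large and $A\subseteq\{1,\dots,N\}$ is 1-free, then*
$$R(A\setminus\mathcal P)\ll\log\log N\cdot\log\log\log N.$$

As a by-product we obtain the sharp form of Croot's theorem. The base is larger than the lower bound $e$ noted in [4].

**Theorem 3.** *The least $N$ such that every $r$-colouring of $\{2,\dots,N\}$ has a monochromatic set of mass $1$ is $e^{(2+o(1))r}$, as $r\to\infty$.*

### Method and credit

The key idea is Croot's. If the Fourier transform of a random subsum is not tiny at a frequency $t$, then most denominators have a multiple close to $t$. Two distinct nearby integers share few prime factors, so one can hope to force these multiples to coincide.

In [2, 4, 7] this is done using the many prime factors of a typical integer, and the atypical integers are discarded. We use only one factorisation $n=\ell b$ of each denominator and regard it as an edge of a bipartite graph. The coincidence then follows from expansion in that graph. This produces *blocks*, sets that have every conceivable subsum in a long interval. We cover almost all of $A\setminus\mathcal P$ by blocks, working at two scales, and glue the blocks together.

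We borrow several other ideas.

- Biased sampling, used to reach all fractions with a given denominator, is taken from Liu and Sawhney [7].
- Fixing a frequency modulo one set of primes, and showing that at most one extension of it matters, appears in the work of Tang and of Li on semiprime denominators (see [6], which describes both). Li treats a specially chosen complete bipartite graph of primes. Our Lemmas 7(a) and 8, and their use in §3.4, adapt his argument.
- Representations are combined through a common denominator in [2] and [1].
- Extracting an expander by maximising a density ratio is a standard device in graph theory.

All arguments are given in full. We quote only classical estimates for primes.

## 2. Blocks

### Notation

The letters $p$ and $\ell$ denote primes. We write $e(\alpha)=e^{2\pi i\alpha}$, and $\|\alpha\|$ for the distance from $\alpha$ to $\mathbb Z$. An integer is *$y$-smooth* if all its prime factors are at most $y$. The $y$-smooth integers have total mass $\Pi(y)=\prod_{p\le y}(1-1/p)^{-1}$. We use the prime number theorem and Mertens' estimates [8, Theorem 2.7]:
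$$\Pi(y)=e^\gamma\log y+O(1),\qquad \sum_{p\le y}\frac1p=\log\log y+c_0+O\Big(\frac1{\log y}\Big),\qquad \sum_{p\le y}\frac{\log p}{p}\ll\log y.$$

Throughout, $N$ is a sufficiently large real number and
$$L=\log N,\qquad T=\log\log N,\qquad z=L^{200}.$$
We write $Q(B)$ for the least common multiple of a finite set $B$.

**Definition.** A nonempty finite set $B$ is an *$\varepsilon$-block* if every integer multiple of $1/Q(B)$ in $[\varepsilon R(B),(1-\varepsilon)R(B)]$ is a subsum of $B$.

An $\varepsilon$-block is also an $\varepsilon'$-block for $\varepsilon'\ge\varepsilon$. If $B$ is an $\varepsilon$-block, then so is every dilate $pB=\{pn:n\in B\}$.

### Gluing

**Lemma 4.** *Let $0<\varepsilon\le1/5$, $\mu>0$ and $g\ge1/(\varepsilon\mu)$. Suppose we are given finitely many disjoint $\varepsilon$-blocks, each of mass at least $\mu$. Then their union can be partitioned into $2\varepsilon$-blocks $K_1,\dots,K_h$, each a union of given blocks, such that*
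$$\gcd(Q(K_i),Q(K_j))<g\qquad(i\ne j).$$

*Proof.* For a union $K$ of $j\ge 1$ given blocks, put
$$d(K)=\varepsilon R(K)+(j-1)/g,\qquad I(K)=[d(K),\,R(K)-d(K)].$$
Since $j/g\le j\varepsilon\mu\le\varepsilon R(K)$, we have $d(K)\le2\varepsilon R(K)$. Hence $I(K)$ has length at least $(1-4\varepsilon)\mu\ge1/g$.

Call $K$ *full* if every multiple of $1/Q(K)$ in $I(K)$ is a subsum of $K$. The given blocks are full, and every full set is a $2\varepsilon$-block. We show that if $K,K'$ are disjoint and full, and $G=\gcd(Q(K),Q(K'))\ge g$, then $K\cup K'$ is full. The lemma follows by merging such pairs for as long as possible.

Let $r\in I(K\cup K')$ be a multiple of $1/Q(K\cup K')$. By Bézout's identity, $r=s+s'$ with $s\in Q(K)^{-1}\mathbb Z$ and $s'\in Q(K')^{-1}\mathbb Z$. We may add any multiple of $1/G$ to $s$ and subtract it from $s'$.

Both $I(K)$ and $I(K')$ have length at least $1/g$, and $d(K\cup K')=d(K)+d(K')+1/g$. Therefore $I(K)\cap(r-I(K'))$ is a closed interval of length at least $1/g\ge1/G$. So we can arrange that $s\in I(K)$ and $s'\in I(K')$. Then $s$ and $s'$ are subsums of $K$ and $K'$ respectively. ∎

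### Covering by blocks

Let $\mathcal G_N$ be the set of $n\le N$ that can be written as
$$n=\ell b,\qquad \ell\text{ prime},\quad \ell\nmid b,\quad \ell>z,\quad b>z\ell. \tag{1}$$
The following proposition is proved in Section 3.

**Proposition 5.** *Every $A\subseteq\mathcal G_N$ with $R(A)\ge1/L$ contains an $L^{-2}$-block of mass at least $L^{-16}$.*

**Corollary 6.** *Suppose that every element of $A\subseteq[1,N]$ has at least two prime factors greater than $z$, counted with multiplicity. After a set of mass $O(\log z)$ is removed, $A$ is a disjoint union of $L^{-2}$-blocks, each of mass at least $L^{-16}$.*

*Proof.* By Proposition 5 we can remove blocks from $A\cap\mathcal G_N$ until the remaining mass is below $1/L$. It remains to bound $R(A\setminus\mathcal G_N)$.

The integers up to $N$ divisible by the square of a prime greater than $z$ have mass $O(L/z)$. Any other element of $A\setminus\mathcal G_N$ has the form $\ell pm$ with $z<\ell<p$ and $pm\le z\ell$. These have mass at most
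$$\sum_{\ell>z}\frac1\ell\sum_{\ell<p\le z\ell}\frac1p\sum_{m\le z}\frac1m\ll(\log z)^2\sum_{\ell>z}\frac1{\ell\log\ell}\ll\log z.\qquad∎$$

## 3. Proof of Proposition 5

### 3.1. An expanding graph

Fix one factorisation (1) for each $n\in A$. By pigeonholing over at most $4L^2$ pairs, there are powers of two $Y,V$ such that the elements with $\ell\in(Y,2Y]$ and $b\in(V,2V]$ have mass at least $1/(4L^3)$. Put $X=YV$. These elements lie in $(X,4X]$, so there are at least $X/(4L^3)$ of them. Moreover
$$Y\ge z/2,\qquad V/Y\ge z/2,\qquad X\le N. \tag{2}$$

Regard each such element $n=\ell b$ as an edge of a bipartite graph. The *left vertices* are the primes $\ell\in(Y,2Y]$, each of weight $1/Y$. The *right vertices* are the integers $b\in(V,2V]$, each of weight $1/V$.

For a vertex set $W$, let $\nu(W)\le2$ be its total weight. Let $m(W)$ be the number of edges inside $W$, divided by $X$. By the arithmetic–geometric mean inequality, $m(W)\le\nu(W)^2/4$.

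Choose a nonempty $W$ maximising $\rho=m(W)/\nu(W)^{3/2}$. From now on we consider only the graph induced on $W$. Let $B\subseteq A$ be its edge set, and put $\delta=L^{-8}$.

Comparison with the whole vertex set gives $\rho\ge L^{-4}$. The bound on $m(W)$ gives $\nu(W)^{1/2}\ge4\rho$. Hence $m(W)\ge64\rho^4$, and so
$$64\delta^2X\le|B|\le X,\qquad R(B)\ge L^{-16}. \tag{3}$$

Suppose $W=W_1\sqcup W_2$, where the parts have weights $\nu_1\le\nu_2$, and put $\nu=\nu_1+\nu_2$. By maximality, the number of edges between the parts is at least
$$X\rho\big(\nu^{3/2}-\nu_1^{3/2}-\nu_2^{3/2}\big)\ge X\rho\,\nu_1\nu^{1/2}\big(1-2^{-1/2}\big)\ge X\rho^2\nu_1.$$
Thus every partition of $W$ satisfies
$$\#\{\text{edges between }W_1\text{ and }W_2\}\ge\delta X\min\{\nu(W_1),\nu(W_2)\}. \tag{4}$$
Since $\nu(W)\ge16\delta>2/Y$, taking $W_1$ to be a single vertex gives
$$\deg\ell\ge\delta V,\qquad\deg b\ge\delta Y \tag{5}$$
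for all left vertices $\ell$ and right vertices $b$.

We shall prove that $B$ is an $L^{-2}$-block. Let $Q_0$ be the product of the left vertices. It divides $\binom{2Y}{Y}$, so by (2) and (5),
$$2N<2^{\delta Y}\le Q_0\le4^Y. \tag{6}$$
For real $t$, define
$$E(t)=\sum_{n\in B}\|t/n\|^2,$$
and let $E_b(t)$ be the same sum restricted to the edges at the right vertex $b$.

### 3.2. Two divisor counts

We use repeatedly that a nonzero integer of absolute value at most $N$ has at most $L$ prime factors greater than $Y$.

Say that an edge $n$ is *$D$-close* to an integer $x$ if some multiple of $n$ lies within distance $DV$ of $x$.

**Lemma 7.** *Let $x\in\mathbb Z$ and $1\le D\le Y$.*

*(a) If $b$ is a right vertex with $b\nmid x$, then at most $3DL$ of the edges $\ell b$ at $b$ satisfy $\ell\mid x$ and are $D$-close to $x$.*

*(b) If $\ell$ is a left vertex with $\ell\nmid x$, then at most $4DV/Y$ of the edges $\ell b$ at $\ell$ satisfy $b\mid x$ and are $D$-close to $x$.*

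*Proof.* (a) At most $2D+1\le3D$ multiples $x'$ of $b$ lie within $DV$ of $x$. Each satisfies $0<|x'-x|\le N$. Every $\ell$ being counted divides one of these differences.

(b) The multiple of $\ell b$ has the form $x+jb$ with $1\le|j|\le D$, and $jb\equiv-x\not\equiv0\pmod\ell$. For each $j$, this confines $b$ to at most one residue class modulo $\ell$. Such a class contains at most $V/Y+1\le2V/Y$ right vertices. ∎

**Lemma 8.** *If $u$ is a multiple of $Q_0$ and $b$ is a right vertex with $b\nmid u$, then $E_b(u)\ge4L^4$.*

*Proof.* Take $D=\delta Y/(6L)$. By (5) and Lemma 7(a), at least $\delta Y/2$ edges $n$ at $b$ are not $D$-close to $u$. Each has $\|u/n\|\ge DV/(4X)=\delta/(24L)$. Hence $E_b(u)\gg YL^{-26}$, and the lemma follows from (2). ∎

### 3.3. The nearby multiples coincide

The next lemma plays the role of Proposition 1 of [4]. Put $H=X/\sqrt Y$.

**Lemma 9.** *If $E(t)\le YL^3$, then some multiple of $Q_0$ lies within distance $H$ of $t$.*

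*Proof.* For each edge $n$, let $x_n$ be a multiple of $n$ nearest to $t$. Put $J=\sqrt Y/L^{20}$, so that $J\ge1$ and $JV\le H$. Call $n$ *good* if $|x_n-t|\le JV$, and *bad* otherwise.

A bad edge has $\|t/n\|\ge J/(4Y)$. By (2), the number of bad edges is therefore at most
$$16Y^2J^{-2}\cdot YL^3=16Y^2L^{43}\le XL^{-150}. \tag{7}$$

*Step 1: one integer is divisible by many vertices.* By (3) and (7), there are at least $2\delta^2X$ good edges. By Cauchy–Schwarz, there are at least $4\delta^4V^2Y$ triples $(\ell,b,b')$ in which $\ell$ is joined to both $b$ and $b'$ by good edges. (We allow $b=b'$.)

Fix $b$ and $b'$. There are at most $(3J)^2$ possibilities for the pair $(x_{\ell b},x_{\ell b'})$, since its entries are multiples of $b$ and $b'$ within $JV$ of $t$. If the entries differ, then $\ell$ divides their difference, which leaves at most $L$ choices for $\ell$. So the number of triples with $x_{\ell b}\ne x_{\ell b'}$ is at most
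$$9V^2J^2L=9V^2YL^{-39}\le\delta^4V^2Y.$$

Hence at least $\delta^4V^2Y$ triples have $x_{\ell b}=x_{\ell b'}$. There are at most $VY$ choices for $(\ell,b)$. So some integer $x$ with $|x-t|\le JV$ is divisible by at least $\delta^4V$ right vertices.

*Step 2: almost every vertex divides $x$.* Let $W_1$ be the set of vertices dividing $x$, and let $W_2=W\setminus W_1$. By Step 1, $\nu(W_1)\ge\delta^4=L^{-32}$.

Every good edge is $2J$-close to $x$. By (7) and both parts of Lemma 7, the number of edges between $W_1$ and $W_2$ is at most
$$XL^{-150}+V\cdot6JL+Y\cdot8JV/Y\le XL^{-100}.$$
By (4), one of $W_1,W_2$ has weight at most $L^{-92}$. This must be $W_2$. In particular $\nu(W_2)\le\delta/2$.

*Step 3: every left vertex divides $x$.* Suppose that a left vertex $\ell$ does not divide $x$. By (5) and Step 2, at least $\delta V/2$ of its neighbours divide $x$.

Apply Lemma 7(b) with $D=\delta Y/16\ge2J$. At least $\delta V/4$ edges $n$ at $\ell$ are not $D$-close to $x$. For these edges $|x_n-t|\ge(D-J)V\ge DV/2$, so $\|t/n\|\ge\delta/128$. By (2),
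$$E(t)\ge2^{-16}\delta^3V>YL^3,$$
a contradiction. Hence $Q_0\mid x$. ∎

### 3.4. Fourier inversion

Write $Q=Q(B)$. Let $r=\theta R(B)$ be a multiple of $1/Q$ with $L^{-2}\le\theta\le1-L^{-2}$. Form $S\subseteq B$ by including each element independently with probability $\theta$. The function
$$F(t)=\mathbb E\,e\big(t(R(S)-r)\big)=e(-rt)\prod_{n\in B}\big(1-\theta+\theta e(t/n)\big)$$
has period $Q$, and its integral over a period is $Q\,\mathbb P(R(S)=r)$. Let $U$ be the set of multiples of $Q_0$ in $[0,Q)$. Then
$$Q\,\mathbb P(R(S)=r)=\int_{-Q_0/2}^{Q_0/2}\ \sum_{u\in U}F(s+u)\,ds. \tag{8}$$
We must show that this is positive.

We have
$$|1-\theta+\theta e(\alpha)|^2=1-4\theta(1-\theta)\sin^2\pi\alpha\le1-8L^{-2}\|\alpha\|^2.$$
Hence $|F(t)|\le\psi(t)^2\le\psi(t)$, where $\psi(t)=\exp(-E(t)/L^2)$. We claim that
$$\sum_{u\in U}\psi(s+u)\le2\quad(s\in\mathbb R),\qquad\quad\sum_{u\in U\setminus\{0\}}\psi(s+u)\le2N^{-8}\quad(|s|\le H). \tag{9}$$

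*Proof of (9).* List the right vertices as $b_1,\dots,b_k$, where $k\le N$. Put
$$Q_i=\operatorname{lcm}(Q_0,b_1,\dots,b_i),\qquad\psi_i(t)=\exp(-E_{b_i}(t)/L^2),$$
so that $\psi=\prod_i\psi_i$. The two endpoints of an edge are coprime, so $\psi_i$ has period $Q_i$. Since there are no isolated vertices, we also have $Q_k=Q$.

Each $u\in U$ has a unique expansion
$$u=\sum_{i=1}^k a_iQ_{i-1},\qquad 0\le a_i<Q_i/Q_{i-1}\le N.$$
For fixed $s$, the factor $\psi_i(s+u)$ depends only on the digits $a_1,\dots,a_i$.

Let $a\ne a'$ be two values of the $i$th digit. Then $(a-a')Q_{i-1}$ is divisible by $Q_0$ but not by $b_i$. By Lemma 8 and the triangle inequality, for every real $t$,
$$4L^4\le E_{b_i}\big((a-a')Q_{i-1}\big)\le2E_{b_i}(t+aQ_{i-1})+2E_{b_i}(t+a'Q_{i-1}).$$
So at most one digit $a$ has $E_{b_i}(t+aQ_{i-1})<L^4$. Every other digit has $\psi_i(t+aQ_{i-1})\le e^{-L^2}\le N^{-10}$. Thus
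$$\sum_a\psi_i(t+aQ_{i-1})\le1+N^{-9}.$$
Summing over $a_k,a_{k-1},\dots,a_1$ in this order proves the first bound in (9).

If $|s|\le H$, then $E_{b_i}(s)\le YH^2/X^2=1$. The exceptional digit for $t=s$ is therefore $0$, and $\sum_{a\ne0}\psi_i(s+aQ_{i-1})\le N^{-9}$. Hence the $u$ whose first nonzero digit is $a_i$ contribute at most $2N^{-9}$. Summing over $i$ proves the second bound. ∎

We now split (8) into four parts.

**(i) $H<|s|\le Q_0/2$.** Here each $s+u$ is at distance greater than $H$ from $Q_0\mathbb Z$. By Lemma 9, $|F(s+u)|\le e^{-YL}\psi(s+u)$. By (6) and (9), this part has absolute value at most $2\cdot4^Ye^{-YL}=o(1)$.

**(ii) $|s|\le H$ and $u\ne0$.** By (9), this part has absolute value at most $4HN^{-8}=o(1)$.

**(iii) $X^{3/5}<|s|\le H$ and $u=0$.** By (2) we have $X\ge L^{500}$ and $X^{3/4}\le H\le X/2$. So $\|s/n\|=|s|/n$ for all $n\in B$, and (3) gives
$$E(s)/L^2\ge\delta^2X^{1/5}/L^2\ge X^{1/10}.$$
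This part has absolute value at most $X\exp(-X^{1/10})=o(1)$.

**(iv) $|s|\le X^{3/5}$ and $u=0$.** For small $\alpha$, uniformly in $\theta$,
$$\log(1-\theta+\theta e(\alpha))=2\pi i\theta\alpha-2\pi^2\theta(1-\theta)\alpha^2+O(|\alpha|^3).$$
The linear terms cancel against $e(-rs)$, because $r=\theta R(B)$. Hence
$$F(s)=\big(1+O(X^{-1/5})\big)e^{-cs^2},\qquad 0\le c=2\pi^2\theta(1-\theta)\sum_{n\in B}n^{-2}\le5/X.$$
So $\operatorname{Re}F(s)$ is positive throughout this range, and it is at least $1/2$ for $|s|\le1$. This part has real part at least $1$.

Therefore (8) is positive, and $r$ is a subsum of $B$. Together with (3), this proves Proposition 5. ∎

## 4. Proof of Theorem 2

Subsets of 1-free sets are 1-free, so we may assume $A\cap\mathcal P=\emptyset$. We must show that $R(A)\ll T\log T$. We may also assume $R(A)\le T^2$. Otherwise we apply the result to a subset with mass in $(T^2-1,T^2]$ and get a contradiction.

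Put
$$M=\exp(T^2),\qquad w=(\log M)^{200}=T^{400}.$$
We shall twice use the following observation. If $\mathcal L_1,\dots,\mathcal L_k$ are sets of primes not exceeding $z$, then
$$\sum_iR(\mathcal L_i)-\sum_{i<j}R(\mathcal L_i\cap\mathcal L_j)\le\sum_{p\le z}\frac1p\ll\log T. \tag{10}$$

### 4.1. Covering $A$

**Claim.** *After a set of mass $O(T\log T)$ is removed, every element of $A$ has a prime factor greater than $z$, and $A$ is a disjoint union of $2T^{-4}$-blocks, each of mass at least $L^{-16}$.*

*Proof.* The $z$-smooth elements have mass at most $\Pi(z)\ll T$, and we remove them. Corollary 6 handles the elements with at least two prime factors greater than $z$.

Every other element is uniquely of the form $pm$, with $z<p\le N$ and $m$ a $z$-smooth integer. Let $A_p$ be the set of $m$ that occur with a given $p$. Removing mass $O(\log T)$ from every $A_p$ removes mass $O(T\log T)$ from $A$. We make three removals.

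1. Remove the $m>M$. The sum of $(\log m)/m$ over all $z$-smooth $m$ equals $\Pi(z)\sum_{\ell\le z}\frac{\log\ell}{\ell-1}\ll T^2$. So this removes mass $O(1)$ from each $A_p$.

2. Remove the $(w\log p)$-smooth $m$. None of them is $(\log p)$-smooth, because $A\cap\mathcal P=\emptyset$. So the mass removed from $A_p$ is at most $\Pi(w\log p)-\Pi(\log p)\ll\log T$.

3. Remove the $m=\ell s$ with $w\log p<\ell\le z$ and $s$ a $w$-smooth integer. Here $p<e^\ell$, so the total mass removed from $A$ is at most
$$\Pi(w)\sum_{w<\ell\le z}\frac1\ell\sum_{p<e^\ell}\frac1p\ll\log w\sum_{\ell\le z}\frac{\log\ell}{\ell}\ll T\log T.$$

Each remaining $m\in A_p$ is at most $M$ and has a prime factor in $(w\log p,z]$. It also has at least two prime factors greater than $w$, counted with multiplicity.

Apply Corollary 6 to $A_p$ with $M$ in place of $N$. After a further removal of mass $O(\log T)$, the set $A_p$ is a disjoint union of $T^{-4}$-blocks $C$ with $R(C)\ge T^{-32}$. The dilates $pC$ are disjoint $T^{-4}$-blocks in $A$. Their masses are too small for the claim, so we glue them.

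Divide the primes $p\in(z,N]$ among $O(T)$ ranges $(P,P^2]$, where $P=z^{2^j}$ and $j\ge0$. In one range, the blocks $pC$ have mass at least $T^{-32}P^{-2}$. Lemma 4 with $g=P^3$ merges them into $2T^{-4}$-blocks $K_1,\dots,K_h$ with $\gcd(Q(K_i),Q(K_j))<P^3$ for $i\ne j$.

We show that $h$ is small. Let $\mathcal L_i$ be the set of primes in $(w\log P,z]$ that divide $Q(K_i)$. The block $K_i$ contains some $pC$. Every element of $C$ is $z$-smooth and divisible by a prime of $\mathcal L_i$. Hence $T^{-32}\le R(C)\le\Pi(z)R(\mathcal L_i)$, which gives
$$R(\mathcal L_i)\ge T^{-34}.$$
For $i\ne j$, the primes in $\mathcal L_i\cap\mathcal L_j$ have product less than $P^3$. There are at most $3\log P$ of them, so
$$R(\mathcal L_i\cap\mathcal L_j)\le3/w.$$
If $h\ge T^{35}$, then (10) applied to $\lceil T^{35}\rceil$ of these sets gives $T-1\ll\log T$, which is false. So $h<T^{35}$.

Over all ranges we have obtained $O(T^{36})$ blocks. Those of mass less than $L^{-16}$ have total mass $o(1)$, and we remove them. ∎

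### 4.2. Bounding the mass of the blocks

Apply Lemma 4 with $g=z$ to the blocks of the claim. We obtain $4T^{-4}$-blocks, which we again call $K_1,\dots,K_h$, with $\gcd(Q(K_i),Q(K_j))<z$ for $i\ne j$.

Each satisfies $R(K_i)<2$. Indeed, if $2\le R(K_i)\le T^2$, then
$$4T^{-4}R(K_i)\le1\le(1-4T^{-4})R(K_i).$$
Since $1$ is a multiple of $1/Q(K_i)$, it would be a subsum of $K_i$.

Put
$$\sigma_i=\sum_{\substack{p\mid Q(K_i)\\ w<p\le z}}\frac1p,\qquad\tau_i=\sum_{\substack{p\mid Q(K_i)\\ p>z}}\frac1p.$$
A prime greater than $z$ divides at most one $Q(K_i)$, so
$$\sum_i\tau_i\le\sum_{z<p\le N}\frac1p\le T. \tag{11}$$

For $i\ne j$, the primes in $(w,z]$ dividing both $Q(K_i)$ and $Q(K_j)$ have mass at most $(\log z)/w$. By (10), there cannot be $\lceil T\rceil$ indices with $\sigma_i\ge1$. So the blocks with $\sigma_i\ge1$ have total mass $O(T)$.

Now suppose $\sigma_i<1$. Every element of $K_i$ has a prime factor greater than $z$. Using $(1-1/p)^{-1}\le e^{2/p}$, we get
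$$R(K_i)\le\Pi(w)\,e^{2\sigma_i}\big(e^{2\tau_i}-1\big).$$
If $\tau_i\le1$, this gives $R(K_i)\ll\tau_i\log T$. If $\tau_i>1$, the same bound holds because $R(K_i)<2$. By (11), these blocks have total mass $O(T\log T)$. This proves Theorem 2. ∎

## 5. Proof of Theorem 1

Partial summation gives
$$\sum_{p\le x}\frac{\log\log p}{p}=\tfrac12(\log\log x)^2+O(1). \tag{12}$$

**Upper bound.** By Mertens' estimates and (12),
$$R(\mathcal P\cap[1,N])\le\sum_{p\le N}\frac{\Pi(\log p)}p=\frac{e^\gamma}2T^2+O(T).$$
Now apply Theorem 2.

**Lower bound.** We refine Pomerance's construction. For a prime $p$, put $y=\frac12\log p$ and $\Lambda_p=\operatorname{lcm}\{1,\dots,\lfloor y\rfloor\}$. Then $\Lambda_p=p^{1/2+o(1)}$. So there is a constant $p_0$ such that the sum of the divisors of $\Lambda_p$ is less than $p$ for all $p>p_0$. Let
$$A=\{pd:\ p_0<p\le\sqrt N,\ d\mid\Lambda_p\}\subseteq[1,N].$$
The largest prime factor of $pd$ is $p$, so these products are distinct.

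Let $S\subseteq A$ be nonempty, and let $p$ be the largest prime dividing an element of $S$. The multiples of $p$ in $S$ contribute $a/(p\Lambda_p)$ to $R(S)$, where $a$ is a nonempty sum of distinct divisors of $\Lambda_p$. Thus $0<a<p$. The other elements of $S$ are coprime to $p$, so $R(S)$ is not an integer. Hence $A$ is 1-free.

If $\ell^{a_\ell}$ is the exact power of $\ell$ dividing $\Lambda_p$, then $\ell^{a_\ell+1}>y$. Therefore
$$\sum_{d\mid\Lambda_p}\frac1d=\Pi(y)\prod_{\ell\le y}\big(1-\ell^{-a_\ell-1}\big)\ge\Pi(y)\Big(1-\frac{\pi(y)}y\Big)=e^\gamma\log\log p+O(1).$$
By (12), $R(A)\ge\frac{e^\gamma}2T^2-O(T)$. ∎

## 6. Proof of Theorem 3

Let $\chi(N)$ be the least number of 1-free sets that partition the integers in $[2,N]$. Theorem 3 is equivalent to $\chi(N)=(\frac12+o(1))L$.

### 6.1. Lower bound for $\chi(N)$

We combine blocks with Croot's use of the inequality $3/e>1$ in [4, §6].

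Let $\mathcal T$ be the set of $n\in\mathcal G_N$ with at least $0.99T$ distinct prime factors greater than $z$. Put $\xi=0.99$. By Rankin's trick, the integers up to $N$ with fewer than $\xi T$ such factors have mass at most
$$\xi^{-\xi T}\,\Pi(z)\prod_{z<p\le N}\Big(1+\frac\xi{p-1}\Big)\ll TL^{\xi-\xi\log\xi}=o(L).$$
Together with the proof of Corollary 6, this gives $R(\mathcal T)=(1+o(1))L$. So it suffices to show that every 1-free $A\subseteq\mathcal T$ has $R(A)\le2+o(1)$, uniformly in $A$.

Apply Proposition 5 repeatedly, and then Lemma 4 with $g=z$. Apart from a set of mass less than $1/L$, this partitions $A$ into $2L^{-2}$-blocks $K_i$ with $\gcd(Q(K_i),Q(K_j))<z$ for $i\ne j$. We have $2L^{-2}R(K_i)\le1$, and $K_i$ is 1-free. Therefore
$$R(K_i)<(1-2L^{-2})^{-1}=1+o(1).$$

Define $\tau_i$ as in §4.2. Then (11) holds, so at most two indices have $\tau_i>T/3$. For every other index,
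$$\tau_i':=\sum_{p\mid Q(K_i),\ p>z}\frac1{p-1}\le1.01\tau_i\le0.34T.$$
Using $j!\ge(j/e)^j$ and $0.34e/0.99<0.94$, we get
$$R(K_i)\le\Pi(z)\sum_{j\ge0.99T}\frac{(\tau_i')^j}{j!}\le\Pi(z)\frac{\tau_i'}{0.34T}\sum_{j\ge0.99T}\Big(\frac{0.34eT}{j}\Big)^j\ll\tau_i\,(0.94)^{0.99T}.$$
By (11), these blocks have total mass $o(1)$. Hence $R(A)\le2+o(1)$.

### 6.2. Upper bound for $\chi(N)$

Suppose that $R(S)<1$, $R(S')<1$ and $\gcd(Q(S),Q(S'))=1$. Then $S\cup S'$ is 1-free, because two rationals with coprime denominators and sum $1$ must both be integers. We cover almost all of the mass of $[2,N]$ by sets of this form with mass close to $2$.

Fix $0<\eta<1/10$ and an integer $v\ge100\eta^{-2}$. Put $q=\prod_{p\le v}p$, and let $N\to\infty$.

Let $\mathcal S$ be the set of integers in $(1/\eta,N]$ with at most $1.2T$ distinct prime factors. With $\xi=1.2$, the integers up to $N$ having more prime factors than this have mass at most
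$$\xi^{-\xi T}\prod_{p\le N}\Big(1+\frac{\xi}{p-1}\Big)\ll L^{\xi-\xi\log\xi}=o(L).$$
So each class $\mathcal S_a=\{n\in\mathcal S:n\equiv a\pmod q\}$ has mass $(1+o(1))L/q$.

Pair $\mathcal S_a$ with $\mathcal S_{a+1}$ for $a=0,2,\dots,q-2$. No prime $p\le v$ divides both an element of $\mathcal S_a$ and an element of $\mathcal S_{a+1}$.

**Claim.** *If $U\subseteq\mathcal S_a$ and $U'\subseteq\mathcal S_{a+1}$ both have mass at least $\eta L/q$, then there are $S\subseteq U$ and $S'\subseteq U'$ with masses in $[1-\eta,1)$ and $\gcd(Q(S),Q(S'))=1$.*

*Proof.* Colour the primes greater than $v$ red or blue, independently and uniformly. Call $n\in U$ red if all its prime factors greater than $v$ are red. Define the blue elements of $U'$ in the same way.

Let $\omega_v(n)$ be the number of distinct prime factors of $n$ greater than $v$, and put
$$Z=\sum_{n\in U\text{ red}}\frac{2^{\omega_v(n)}}n.$$
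Then $\mathbb EZ=R(U)$ and
$$\mathbb EZ^2=\sum_{n,n'\in U}\frac{2^{\omega_v(\gcd(n,n'))}}{nn'}=\sum_dR(\{n\in U:d\mid n\})^2,$$
where $d$ runs over the squarefree integers coprime to $q$.

The term $d=1$ equals $(\mathbb EZ)^2$. Every other $d$ exceeds $v$. For such $d$, the quotients $n/d$ lie in one residue class modulo $q$, so $R(\{n\in U:d\mid n\})\le2L/(qd)$. Thus $\operatorname{Var}Z\le4L^2/(q^2v)$. By Chebyshev's inequality,
$$\mathbb P\big(Z<R(U)/2\big)\le16/(v\eta^2)<1/2.$$

The same holds for the blue elements of $U'$. So for some colouring, the red elements of $U$ and the blue elements of $U'$ each have mass at least $2^{-1.2T}\eta L/(2q)$. This exceeds $1$ for large $N$, since $1.2\log2<1$. Every red element of $U$ is coprime to every blue element of $U'$. Each element has reciprocal less than $\eta$, so we can choose $S$ and $S'$ among them with the required masses. ∎

For each pair of classes, remove sets $S\cup S'$ given by the claim until one class has remaining mass below $\eta L/q$. This takes at most $(1+o(1))L/((1-\eta)q)\le2L/q$ steps. Each step changes the difference between the two remaining masses by at most $\eta$. So the two classes retain total mass at most $(4\eta+o(1))L/q$.

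There are $q/2$ pairs. We have therefore used at most $(1+o(1))L/(2(1-\eta))$ 1-free sets, and the uncovered integers in $[2,N]$ have mass at most $(2\eta+o(1))L$.

Split the uncovered integers into singletons, and merge two parts whenever their total mass is less than $1$. At the end every part is 1-free, and at most one has mass below $1/2$. So there are at most $(4\eta+o(1))L$ parts.

Hence $\chi(N)\le(\frac12+O(\eta))L$ for large $N$. Since $\eta$ is arbitrary, Theorem 3 follows. ∎

## References

[1] R. Agrawal, *Unit fraction representations using shifted Golomb primes*, arXiv:2611.06798.

[2] T. F. Bloom, *On a density conjecture about unit fractions* (with an appendix by T. F. Bloom and B. Mehta), J. Eur. Math. Soc. 27 (2025), 4563–4589.

[3] T. F. Bloom, *Erdős Problems*, Problem 47, https://www.erdosproblems.com/47.

[4] E. S. Croot III, *On a coloring conjecture about unit fractions*, Ann. of Math. 157 (2003), 545–556.

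[5] P. Erdős and R. L. Graham, *Old and New Problems and Results in Combinatorial Number Theory*, Monographies de L'Enseignement Mathématique 28, Geneva, 1980.

[6] S. Li, *Unit fractions with semiprime denominators: an elementary proof of Erdős Problem #306*, arXiv:2609.32140.

[7] Y. P. Liu and M. Sawhney, *On further questions regarding unit fractions*, arXiv:2404.07113.

[8] H. L. Montgomery and R. C. Vaughan, *Multiplicative Number Theory I: Classical Theory*, Cambridge University Press, 2007.
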